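# The character classifies quasi-representations of every MF group with the Haagerup property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weinberger, Wu and Yu proved that the character is a complete stable invariant for quasi-representations of a Haagerup group whose full C\*-algebra is quasidiagonal and has the lifting property. We remove both C\*-algebraic hypotheses. It suffices that the group itself be MF, for instance residually finite. The main step is to prove that the full C\*-algebra of an MF Haagerup group is MF, and that it is quasidiagonal if the group is residually finite. The remaining MF hypothesis can be dropped from the quantitative theorem only if every Haagerup group is MF.

## 1. Introduction

Groups are countable and discrete, and $C^*(G)$ is the full group C\*-algebra. A *control* is a pair $c=(F,\varepsilon)$ with $e\in F\subset G$ finite and $\varepsilon>0$. We write $c'\succeq c$ if $F'\supset F$ and $\varepsilon'\le\varepsilon$. For a unitary-valued map $q$ on $FF$, put
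$$\operatorname{def}_F(q)=\max_{g,h\in F}\|q(g)q(h)-q(gh)\|.$$
Let $\mathrm{QR}(c)$ be the Grothendieck group of homotopy classes of finite-dimensional $q$ with $\operatorname{def}_F(q)<\varepsilon$, and let $\mathrm{QR}(G)=\varprojlim_c\mathrm{QR}(c)$.

Let $P_d$ be the Rips complex of $G$ for a proper right-invariant metric. Call $c$ *$d$-admissible* if $F\supset B(e,4d)$ and $\varepsilon\le1/4$. For such $c$, Weinberger, Wu and Yu [WWY, §4] construct compatible *characters* $\chi_d:\mathrm{QR}(c)\to K_G^0(P_d)$. These induce
$$\chi:\mathrm{QR}(G)\to\varprojlim_dK^0_G(P_d).$$

Consider the following uniqueness and existence statements.

* **(U)** For every control $c$ there are $d$ and a $d$-admissible $c'\succeq c$ such that every $x\in\mathrm{QR}(c')$ with $\chi_d(x)=0$ restricts to $0$ in $\mathrm{QR}(c)$.
* **(E)** For every $d$ and every $d$-admissible $c$ there is $d'\ge d$ such that $z|_{P_d}\in\chi_d(\mathrm{QR}(c))$ for all $z\in K_G^0(P_{d'})$.

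They contain the two quantitative conclusions of [WWY, Theorem 1.2]. They also imply that $\chi$ is an isomorphism. Indeed, take an increasing cofinal sequence of controls $c_n$ with $c_n$ being $n$-admissible. The kernels and the cokernels of the maps $\chi_n$ form pro-zero towers, so their $\varprojlim$ and $\varprojlim^1$ vanish.

### Previous results

* [WWY, Theorem 1.4] proves the isomorphism and its quantitative form when $G$ has the Haagerup property and $C^*(G)$ is quasidiagonal and has the lifting property. Their Theorem 1.3 assumes instead a comparison property, QR-quasidiagonality, which they deduce from these two hypotheses on $C^*(G)$.
* Independently, Willett [Wi, Theorem 1.1] proves the isomorphism for torsion-free Haagerup groups such that $C^*(G)$ is quasidiagonal and has the local lifting property (LLP). Dadarlat and Glebe treat torsion-free amenable groups; see [Wi, §1.1].
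* The LLP fails for $F_2\times F_2$ [Io, Ro], and hence for every group containing it. Bunke [Bu] identifies $\mathrm{QR}(G)$ with Hausdorffized $E$-theory when $C^*(G)$ belongs to a class generated, in a homotopical sense, by nuclear quasidiagonal algebras. His examples include finite direct products of free products of amenable groups, such as $F_2\times F_2$.

Each of these results assumes structural information about $C^*(G)$.

### New results

A C\*-algebra is *MF* if it embeds in some $\mathcal Q=\prod_n M_{k_n}/\bigoplus_n M_{k_n}$. A group is *MF* if it embeds in some $U(\mathcal Q)$ [CDE]. Locally residually finite groups are MF, and so are residually amenable groups, by [TWW]. The *Haagerup property* means that the constant function $1$ is a pointwise limit of normalized positive definite functions in $c_0(G)$.

**Theorem A.** *Let $G$ be an MF group with the Haagerup property. Then* (U) *and* (E) *hold, and $\chi$ is an isomorphism.*

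If $C^*(G)$ is quasidiagonal, then $G$ is MF. So the hypotheses of Theorem A are weaker than those of [WWY, Theorem 1.4] and [Wi, Theorem 1.1]. Besides the examples of Bunke mentioned above, the theorem covers every residually finite Haagerup group and every linear Haagerup group. These include (see [CCJJV, GHW]):

* all discrete subgroups of finite products of the groups $SO(n,1)$ and $SU(n,1)$;
* all countable subgroups of $GL_2(K)$, for any field $K$, such as $SL_2(\mathbb Z[1/p])$ and the Hilbert modular groups;
* all finitely generated Coxeter groups and right-angled Artin groups, and all their subgroups.

Theorem A follows from the next two theorems.

**Theorem B.** *Let $G$ have the Haagerup property. If $G$ is MF, then $C^*(G)$ is MF. If $G$ is residually finite, then $C^*(G)$ is quasidiagonal.*

Quasidiagonality of $C^*(G)$ was known for particular families, such as amenable groups [TWW], $F_n\times F_n$ [BO, Proposition 7.4.5] and right-angled Artin groups [At].

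Say that $G$ *has $\gamma=1$* if there are a separable proper $G$-C\*-algebra $D$ and classes $\beta\in KK^G(\mathbb C,D)$ and $\alpha\in KK^G(D,\mathbb C)$ with $\beta\otimes_D\alpha=1$. Haagerup groups have $\gamma=1$ by the Higson–Kasparov theorem [HK]; see also [WWY, §9.1].

**Theorem C.** *If $G$ has $\gamma=1$ and $C^*(G)$ is MF, then* (U) *and* (E) *hold.*

We do not know whether every Haagerup group is MF. Dropping the MF hypothesis from Theorem A is equivalent to answering this positively. Recall that $\mathbb Z/2\wr G$ has the Haagerup property whenever $G$ does [CSV].

**Theorem D.** *A Haagerup group $G$ is MF if and only if* (U) *and* (E) *hold for $\mathbb Z/2\wr G$.*

**Methods and credit.** The proof of Theorem B uses the tridiagonal projection from Voiculescu's proof of homotopy invariance of quasidiagonality [Vo], and the spectral radius argument of Cowling, Haagerup and Howe [CHH]. We move a given representation in $k$ small steps, tensoring each time with a $c_0$-representation. The endpoint need not be weakly contained in the regular representation. The new observation is that Voiculescu's construction needs only a subspace of size $e^{O(k)}$, on which distant matrix coefficients are superexponentially small in $k$. On that subspace the endpoint is close to a multiple of the regular representation.

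The proof of Theorem C adapts the localization and cancellation of the Bott element from [WWY, §9]. We carry these out over residually finite-dimensional algebras built from the quasi-representations themselves, which makes completely positive lifting unnecessary.

## 2. Proof of Theorem B

Let $\lambda$ be the left regular representation. In this section, $S\subset G$ is finite and symmetric and contains $e$. The first lemma is standard.

**Lemma 2.1.** *If $G$ is MF, there are asymptotically multiplicative maps $\sigma_m:G\to U(k_m)$ and unit vectors $v_m$ with $\langle\sigma_m(g)v_m,v_m\rangle\to0$ for all $g\ne e$. If $G$ is residually finite, the $\sigma_m$ can be taken to be representations.*

*Proof.* Lift an embedding $G\to U(\mathcal Q)$ to unitary-valued maps $\tau_n$, and fix $g\neq e$. For some $b>0$ and infinitely many $n$, the matrix $\tau_n(g)$ has an eigenvalue $\zeta$ with $|\zeta-1|\ge b$. Then $1\oplus\tau_n$ has a unit vector whose coefficient at $g$ has modulus $|1+\zeta|/2\le(1-b^2/4)^{1/2}<1$.

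A fixed tensor power makes this coefficient as small as desired. Taking $n$ large then makes the defect as small as desired. Tensor these maps over finitely many $g$, and take a diagonal sequence. For residually finite $G$, use the regular representations of finite quotients. ∎

**Lemma 2.2.** *Let $G$ be MF, let $\rho$ be a unitary representation on $H$, and let $p$ be a nonzero finite-rank projection on $H$. Suppose that for some $n\ge1$ and $\kappa>0$,*
$$\sum_{g\in S^{2n}}\|p\rho(g)p\|\le(1+\kappa)^{2n}.$$
*Then for all large $m$ there are a finite multiple $\sigma$ of $\sigma_m$ and an isometry $W:pH\to H_\sigma$ with*
$$\|W^*\sigma(s)W-p\rho(s)p\|<3\kappa\qquad(s\in S).$$

*Proof.* Let $x=\sum_{s\in S}a_s\otimes s$, where the $a_s$ are matrices of any size. Write $(x^*x)^n=\sum_{g\in S^{2n}}c_g\otimes g$. Each Fourier coefficient satisfies $\|c_g\|\le\|\lambda(x)\|^{2n}$. For a unit vector $v$ in the range of $1\otimes p$, Jensen's inequality gives
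$$\|\rho(x)v\|^{2n}\le\langle\rho(x^*x)^nv,v\rangle\le\sum_g\|c_g\|\,\|p\rho(g)p\|\le(1+\kappa)^{2n}\|\lambda(x)\|^{2n}.$$
So the unital self-adjoint map $\lambda(s)\mapsto p\rho(s)p$, defined on the operator system $\operatorname{span}\lambda(S)$, has cb-norm at most $1+\kappa$. Such a map is within $2\kappa$ of a unital completely positive (u.c.p.) map [BO, Appendix B]. Extend the latter to $B(\ell^2G)$ by Arveson's theorem.

A u.c.p. map from $B(\ell^2G)$ to a matrix algebra is a pointwise limit of normal u.c.p. maps [BO, §1.6]. By Stinespring's theorem and truncation, there are a finite set $X\subset G$ and an isometry $W_0:pH\to\ell^2(X)\otimes\mathbb C^r$ with
$$\|W_0^*(\lambda(s)\otimes1)W_0-p\rho(s)p\|<3\kappa\qquad(s\in S).$$

Define $Y_m$ on $\ell^2(X)$ by $Y_m\delta_g=\sigma_m(g)v_m$. Then $Y_m^*Y_m\to1$, and $Y_m^*\sigma_m(s)Y_m$ converges to the compression of $\lambda(s)$ to $\ell^2(X)$. For large $m$, take $\sigma=\sigma_m\otimes 1_r$ and let $W$ be the polar part of $(Y_m\otimes1)W_0$. ∎

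**Proposition 2.3.** *Let $G$ be an MF group with the Haagerup property. Let $\pi$ be a unitary representation, $0\neq L_0\subset H_\pi$ a finite-dimensional subspace, and $0<\delta<1$. Then there are*

* *a representation $\rho$ containing $\pi$,*
* *a finite-dimensional unitary-valued map $\sigma$ on $G$ with $\operatorname{def}_S(\sigma)<\delta$, and*
* *a finite-rank projection $\Pi$ on $H_\rho\oplus H_\sigma$ whose range contains $L_0$,*

*such that $\|[\Pi,\rho(s)\oplus\sigma(s)]\|\le14\delta$ for all $s\in S$. If $G$ is residually finite, $\sigma$ can be taken to be a representation.*

*Proof.* **Step 1: constants.** Choose a normalized positive definite $\varphi_0\in c_0(G)$ and $\vartheta\in(0,1)$ such that
$$\varphi=(1-\vartheta)\varphi_0+\vartheta1_{\{e\}}$$
satisfies $2-2\operatorname{Re}\varphi(s)\le\delta^2$ on $S$. Let $(\omega,H_\omega,\xi)$ be the GNS triple of $\varphi$. Then $\|\omega(s)\xi-\xi\|\le\delta$ for $s\in S$.

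Put $\kappa=\delta^2/6$. Fix positive integers $\ell$ and $M$ with $\ell\ge\delta^{-2}$ and $2|S|^3\le(1+\kappa)^{2M}$. The numbers
$$\mu_R=\sup\{|\varphi(g)|:g\in\langle S\rangle\setminus S^R\}\qquad(\sup\emptyset=0)$$
tend to $0$ as $R\to\infty$. So we can fix $k\ge1$ such that, with $R=(k+1)\ell\le 2k\ell$,
$$|S|^{2\ell(2M+1)}\mu_R\le\vartheta.\tag{2.1}$$

**Step 2: a chain of subspaces.** For $0\le j\le k$, let $\rho_j=\pi\otimes\omega^{\otimes j}$ act on $H_j$. Embed $H_j$ in $H_{j+1}$ by $v\mapsto v\otimes\xi$. Define finite-dimensional spaces $L_0\subset L_1\subset\dots\subset L_R$ by
$$L_{m+1}=\sum_{s\in S}\rho_j(s)L_m\subset H_j\qquad(j\ell\le m<(j+1)\ell).$$
Let $p_m$ be the projection onto $L_m$.

For $a=(a_1,\dots,a_k)\in G^k$, put $\xi_a=\omega(a_1)\xi\otimes\dots\otimes\omega(a_k)\xi$. Each step of the recursion multiplies the first $j$ coordinates of $a$ by a single element of $S$. Hence
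$$L_R\subset H_\pi\otimes\operatorname{span}\{\xi_a:a\in\Omega\}$$
for a set $\Omega\subset(S^R)^k$ with $|\Omega|\le|S|^R$.

**Step 3: comparison with a finite-dimensional map.** Define $Y:\ell^2(\Omega)\to H_\omega^{\otimes k}$ by $Y\delta_a=\xi_a$. The Gram matrix of the vectors $\omega(g)\xi$, $g\in S^R$, is at least $\vartheta\cdot1$. The matrix $Y^*Y$ is a principal submatrix of its $k$th tensor power, so $Y^*Y\ge\vartheta^k$.

Let $g\in\langle S\rangle\setminus S^{3R}$. The entries of $Y^*\omega^{\otimes k}(g)Y$ are the products $\prod_i\varphi(b_i^{-1}ga_i)$ with $a,b\in\Omega$. No $b_i^{-1}ga_i$ lies in $S^R$, so each entry has modulus at most $\mu_R^k$. Therefore
$$\|p_R\rho_k(g)p_R\|\le\vartheta^{-k}|S|^R\mu_R^k.$$
Using this bound outside $S^{3R}$, the trivial bound inside it, and (2.1), we get
$$\sum_{g\in S^{2MR}}\|p_R\rho_k(g)p_R\|\le|S|^{3R}+\Big(\frac{|S|^{2\ell(2M+1)}\mu_R}{\vartheta}\Big)^k\le2|S|^{3R}\le(1+\kappa)^{2MR}.$$

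Lemma 2.2 gives $\sigma$ with $\operatorname{def}_S(\sigma)<\delta$ and an isometry $W:L_R\to H_\sigma$. If $v\in L_{R-1}$ is a unit vector and $s\in S$, then $\rho_k(s)v\in L_R$, and so
$$\|\sigma(s)Wv-W\rho_k(s)v\|^2=2-2\operatorname{Re}\langle W^*\sigma(s)Wv,\rho_k(s)v\rangle\le6\kappa=\delta^2.$$
The same estimate holds for the adjoints, because $S$ is symmetric.

Put $H_{k+1}=H_\sigma$ and $\rho_{k+1}=\sigma$, and identify $L_R$ with $WL_R$. For every $0\le j\le k$, the space $L_{(j+1)\ell}$ now lies in both $H_j$ and $H_{j+1}$. For unit vectors $v\in L_{(j+1)\ell-1}$ and $s\in S$,
$$\|\rho_{j+1}(s)v-\rho_j(s)v\|\le\delta,\qquad\|\rho_{j+1}(s)^*v-\rho_j(s)^*v\|\le\delta.\tag{2.2}$$

**Step 4: the projection.** Put
$$h_j=\frac1\ell\sum_{m=j\ell}^{(j+1)\ell-1}p_m\quad(0\le j\le k),\qquad h_{-1}=0,\qquad h_{k+1}=1_{H_{k+1}}.$$
These positive contractions satisfy $h_{j+1}h_j=h_j$. The map
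$$J:H_{k+1}\to\bigoplus_{j=0}^{k+1}H_j,\qquad Jv=\big((h_j-h_{j-1})^{1/2}v\big)_j,$$
is an isometry. The projection $\Pi=JJ^*$ has finite rank, and its range contains $L_0\subset H_0$. It is tridiagonal, with
$$\Pi_{jj}=h_j-h_{j-1},\qquad\Pi_{j,j+1}=\Pi_{j+1,j}=(h_j-h_j^2)^{1/2}.$$

Fix $0\le j\le k$. Both $\rho_j(s)$ and its adjoint map $L_m$ into $L_{m+1}$ for $j\ell\le m<(j+1)\ell$. So $\rho_j(s)$ is block tridiagonal with respect to the eigenspaces of $h_j$ for the values $1,1-1/\ell,\dots,0$. The function $(t-t^2)^{1/2}$ changes by at most $\ell^{-1/2}$ on an interval of length $1/\ell$. Hence
$$\|[h_j,\rho_j(s)]\|\le2/\ell\le2\delta,\qquad\|[(h_j-h_j^2)^{1/2},\rho_j(s)]\|\le2\ell^{-1/2}\le2\delta.$$

Both $h_j$ and $(h_j-h_j^2)^{1/2}$ are supported on $L_{(j+1)\ell-1}$. By (2.2), replacing one occurrence of $\rho_j(s)$ by $\rho_{j+1}(s)$ in these commutators costs at most $\delta$. So the diagonal entries of $[\Pi,\bigoplus_j\rho_j(s)]$ have norm at most $6\delta$, and the entries on the two adjacent diagonals have norm at most $4\delta$. The commutator therefore has norm at most $14\delta$. Take $\rho=\rho_0\oplus\dots\oplus\rho_k$. ∎

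*Proof of Theorem B.* Let $\pi$ be a faithful representation of $C^*(G)$ on a separable Hilbert space. Apply Proposition 2.3 with sets $S_n\uparrow G$, with $\delta_n\to0$, and with increasing subspaces whose union is dense in $H_\pi$.

The compressions $g\mapsto\Pi_n(\rho_n(g)\oplus\sigma_n(g))\Pi_n$ are asymptotically unitary and asymptotically multiplicative. So they define a \*-homomorphism $C^*(G)\to\mathcal Q$. Compressing further to the chosen subspaces of $H_\pi$ shows that it is isometric on $\mathbb C[G]$. Hence $C^*(G)$ is MF.

If the $\sigma_n$ are representations, the compressions extend to u.c.p. maps on $C^*(G)$. These maps are asymptotically multiplicative and asymptotically isometric, so $C^*(G)$ is quasidiagonal. ∎

## 3. The character and the algebras $B_\eta$

### 3.1. The character

We recall the construction in [WWY, §4]. The group acts on $P_d$ on the right. Let $\theta(x)$ be the barycentric coordinate of $x\in P_d$ at $e$. For an $n$-dimensional $q$, put
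$$I_q(x)v=\sum_g\theta(xg)^{1/2}\delta_g\otimes q(g)^*v,\qquad a_q(x)=\sum_g\theta(xg)\,\lambda_gI_q(xg)I_q(xg)^*\lambda_g^*.$$
The isometry $I_q(x)$ is defined wherever the required values of $q$ are. Comparing coordinates gives
$$\|\lambda_gI_q(xg)-I_q(x)q(g)\|\le\max\{\|q(g)q(g^{-1}h)-q(h)\|:\theta(xh)\ne0\}.\tag{3.1}$$
Consequently, if $F\supset B(e,4d)$, the spectrum of the equivariant field $a_q$ lies within $2\operatorname{def}_F(q)$ of $\{0,1\}$. The range of $E_q=1_{[1/2,\infty)}(a_q)$ is a $G$-vector bundle $V_q$, and $\chi_d(q)=[V_q]$.

By (3.1), $E_q$ is close to $I_qI_q^*$ on any given compact set once $q$ is accurate enough. This gives the following local trivialization.

**(T)** *Let $X\subset P_d$ be compact, $S\subset G$ finite, and $\nu>0$. At a sufficiently strong control, the contractions $w_q(x)=E_q(x)I_q(x):\mathbb C^n\to V_q(x)$ satisfy, for all $x\in X$ and $s\in S$,*
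$$\|w_q(x)^*w_q(x)-1\|<\nu,\quad\|w_q(x)w_q(x)^*-E_q(x)\|<\nu,\quad\|\lambda_sw_q(xs)-w_q(x)q(s)\|<\nu.$$

Let $A_d=C_0(P_d)\rtimes G$. It is the algebra of continuous equivariant functions $P_d\to\mathcal K(\ell^2G)$, where $fu_g$ corresponds to the matrix with $(h,hg)$ entry $f(xh)$. Taking ranges of projections gives the standard identification $K_0(A_d)=K^0_G(P_d)$ [LO, EM]. The trivial line bundle $\mathbf 1$ corresponds to the projection $p_\theta$ with entries $(\theta(xh)\theta(xk))^{1/2}$. Expanding the definition of $a_q$ gives a finite sum
$$a_q=\sum_{h,k\in B(e,d)}a_{h,k}\otimes q(h)^*q(k),\tag{3.2}$$
with $a_{h,k}\in A_d$ independent of $q$.

### 3.2. The algebras $B_\eta$

Fix $F$. From now on $S=FF$, and $\Lambda$ is the free group on the set $S$. For $\eta>0$, let $B_\eta$ be the separated completion of $\mathbb C[\Lambda]$ for the seminorm
$$\|x\|=\sup\{\|q(x)\|:q\text{ finite-dimensional},\ \operatorname{def}_F(q)\le\eta\}.$$
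This algebra is separable, unital and residually finite-dimensional (RFD). Its unital finite-dimensional representations are exactly the $q$ with $\operatorname{def}_F(q)\le\eta$. Denote its generators by $x_s$.

Call a family of unitaries $(v_s)_{s\in S}$ in a C\*-algebra *$\eta$-matricial* if $x_s\mapsto v_s$ extends to a \*-homomorphism on $B_\eta$. The family is then $\eta'$-matricial for all $\eta'\geq\eta$.

**Lemma 3.1.**

1. *If $C^*(G)$ is MF, then every unitary representation of $G$ is $\eta$-matricial for every $\eta>0$.*
2. *If $v$ is $\eta$-matricial and $v'_s$ are unitaries with $\|v'_s-v_s\|\le\kappa$, then $v'$ is $(\eta+3\kappa)$-matricial.*
3. *If $v$ is $\eta$-matricial and $q$ is finite-dimensional with $\operatorname{def}_F(q)\le\kappa$, then $q\otimes v$ is $(\eta+\kappa)$-matricial.*

*Proof.* (1) Embed $C^*(G)$ unitally in some $\mathcal Q$, and lift the elements of $S$ to sequences of unitaries. Their defects are eventually at most $\eta$. So there is a canonical \*-homomorphism $B_\eta\to C^*(G)$.

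(2) Let $\mathbb T_\kappa=\{z\in\mathbb T:|z-1|\le\kappa\}$. Let $C$ be the unital full free product of $B_\eta$ with copies of $C(\mathbb T_\kappa)$, having generators $z_s$ for $s\in S$. Unital full free products of RFD algebras are RFD [EL]. Every finite-dimensional representation of $C$ sends $(z_sx_s)$ to a family with defect at most $\eta+3\kappa$. So $(z_sx_s)$ is $(\eta+3\kappa)$-matricial. Now map $x_s\mapsto v_s$ and $z_s\mapsto v'_sv_s^*$.

(3) Apply the same reasoning to the family $(q(s)\otimes x_s)$ in the RFD algebra $M_n\otimes B_\eta$. ∎

Suppose that $(F,\varepsilon)$ is $d$-admissible and $\eta<\varepsilon$. Substitute the generators $x_s$ for $q(s)$ in (3.2). Since $B_\eta$ is RFD, the resulting element of $A_d\otimes B_\eta$ has spectrum within $2\eta$ of $\{0,1\}$. Let $E\in A_d\otimes B_\eta$ be its spectral projection for $[1/2,\infty)$.

**Lemma 3.2.** *Let $0<\eta<\varepsilon$.*

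1. *If unital finite-dimensional representations $q,q'$ of $B_\eta$ have the same class in $KK(B_\eta,\mathbb C)$, then $[q]=[q']$ in $\mathrm{QR}(F,\varepsilon)$.*
2. *If $(F,\varepsilon)$ is $d$-admissible, then $[E]\otimes_{B_\eta}y\in\chi_d(\mathrm{QR}(F,\varepsilon))$ for every $y\in KK(B_\eta,\mathbb C)$.*

*Proof.* Let $\tau_0$ be a faithful countable direct sum of unital finite-dimensional representations of $B_\eta$, each repeated infinitely often.

(1) Pairing with $[1]$ shows that $q$ and $q'$ have the same dimension. By the stable uniqueness theorem of Dadarlat and Eilers [DE, Theorem 3.8], there are a representation $\tau$ and unitaries $U_n\in1+\mathcal K$ with
$$\|U_n(q\oplus\tau)(b)U_n^*-(q'\oplus\tau)(b)\|\to0\qquad(b\in B_\eta).$$
The $U_n$ asymptotically commute with $1\oplus\tau(1)$, so we may take $\tau$ unital. By Voiculescu's theorem, $\tau\oplus\tau_0$ is approximately unitarily equivalent to $\tau_0$. So we may take $\tau=\tau_0$.

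Fix $\kappa>0$ with $\eta+3\kappa<\varepsilon$. For large $n$, approximate $U_n$ by a unitary that is the identity on all but finitely many summands of $\tau_0$. This gives a finite-dimensional $r$ with $\operatorname{def}_F(r)\le\eta$, and a unitary $U$ such that $U(q\oplus r)U^*$ is within $\kappa$ of $q'\oplus r$ on $S$. Join $U$ to $1$, and join the nearby unitaries by short geodesics. The result is a homotopy from $q\oplus r$ to $q'\oplus r$ with defect at most $\eta+3\kappa<\varepsilon$.

(2) This is Dadarlat's compression argument [Da]. Represent $y$ by a Cuntz pair $(\phi_+,\phi_-)$, and add $\tau_0$ to both representations. By Voiculescu's theorem there are finite-rank projections $p_n\uparrow1$ that asymptotically commute with the range of $\phi_-$. Since $\phi_+-\phi_-$ takes compact values, the same holds for $\phi_+$.

The class $[E]\otimes y$ is the difference class of the projections $E_\pm=(\mathrm{id}\otimes\phi_\pm)(E)$. These projections asymptotically commute with $1\otimes p_n$. Their compressions by $1\otimes(1-p_n)$ asymptotically agree, because $E_+-E_-\in A_d\otimes\mathcal K$. So for large $n$, the class $[E]\otimes y$ is the difference of the classes of the almost projections $(1\otimes p_n)E_\pm(1\otimes p_n)$.

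Cut down $p_n\phi_\pm(x_s)p_n$ by the spectral projection of $p_n\phi_\pm(1)p_n$ near $1$, and take polar parts. This gives finite-dimensional unitary-valued maps $q_{\pm,n}$ with
$$\|q_{\pm,n}(s)-p_n\phi_\pm(x_s)p_n\|\to0,\qquad\limsup_n\operatorname{def}_F(q_{\pm,n})\le\eta.$$
By (3.2) and functional calculus, $\|E_{q_{\pm,n}}-(1\otimes p_n)E_\pm(1\otimes p_n)\|\to0$. Hence $[E]\otimes y=\chi_d([q_{+,n}]-[q_{-,n}])$ for large $n$. ∎

## 4. Proof of Theorem C

Assume that $C^*(G)$ is MF, and fix $D,\beta,\alpha$ as in the definition of $\gamma=1$. Thus $D$ is a $G$-$C_0(Z)$-algebra for a locally compact proper $G$-space $Z$. Crossed products are full, $j$ is Kasparov's descent [Ka], and $\mathsf t:C^*(G)\to\mathbb C$ is the trivial representation.

### 4.1. Cycles and their localization

The free group $\Lambda$ acts on every $G$-algebra through the homomorphism $\Lambda\to G$. A *$\Lambda$-cycle* over a $G$-algebra $D'$ is a triple $b=(\mathcal E,v,T)$. Here $(\mathcal E,v)$ is a countably generated graded $\Lambda$-Hilbert $D'$-module, and $T$ is an odd self-adjoint contraction whose *errors*
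$$1-T^2,\qquad v_sTv_s^{-1}-T\quad(s\in S)$$
are compact.

Call $b$ *$\eta$-matricial* if the unitaries $v_s\otimes u_s$ on $\mathcal E\otimes_{D'}(D'\rtimes G)$ are $\eta$-matricial. Together with $T\otimes1$ they then define a class
$$\langle b\rangle\in KK(B_\eta,D'\rtimes G).$$
By Lemma 3.1(1), a $G$-equivariant cycle is $\eta$-matricial for every $\eta$. Its class is the pullback of its descent along $B_\eta\to C^*(G)$. For an $n$-dimensional $q$, write $q\otimes b=(\mathbb C^n\otimes\mathcal E,q\otimes v,1\otimes T)$.

**Lemma 4.1.** *For every $\kappa>0$ there is $\kappa'>0$ with the following property. Let $I\subset D'$ be an invariant ideal, and let $(\mathcal E,v,T)$ be a $\Lambda$-cycle whose errors are within $\kappa'$ of $\mathcal K(\mathcal EI)$. Then there is a norm-continuous path of $\Lambda$-cycles $(\mathcal E,v^t,T_t)$, with $\|v^t_s-v_s\|\le\kappa$, from this cycle to one whose errors lie in $\mathcal K(\mathcal EI)$.*

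*Proof.* Put $T_1=g(T)$, where $g(x)=\max(-1,\min(1,2x))$. Then $T_1-T$ is compact. Let $T_t$ be the straight path from $T$ to $T_1$.

Work in the quotient $\mathcal L(\mathcal E)/\mathcal K(\mathcal EI)$, and assume $\kappa'<1/4$. There $T_1$ and $T_1^s=v_sT_1v_s^{-1}$ are self-adjoint unitaries at distance at most $3\kappa'$. The polar part $w_s$ of $(1+T_1T_1^s)/2$ is an even unitary with $w_sT_1^sw_s^*=T_1$. Moreover $w_s-1$ lies in the image of $\mathcal K(\mathcal E)$ and has norm $O(\kappa')$.

Lift $-i\log w_s$ to an even self-adjoint $y_s\in\mathcal K(\mathcal E)$ of the same norm. Put $v^t_s=e^{ity_s}v_s$. This defines an action because $\Lambda$ is free, and it has the required properties when $\kappa'$ is small. ∎

Let $O$ range over the invariant open subsets of $Z$ with $G$-compact closure. Put $D_O=C_0(O)D$, with inclusion $i_O:D_O\to D$. These ideals have dense union, and $D_O$ is a $G$-$C_0(\overline O)$-algebra.

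**Lemma 4.2.** *For every $\kappa>0$ there are $O$ and a $\Lambda$-cycle $b=(\mathcal E,v,T)$ over $D_O$ with the following two properties.*

1. *On $S$, the action $v$ is within $\kappa$ of an action of $G$.*
2. *For all $\eta\ge5\kappa$ and all finite-dimensional $q$ with $\operatorname{def}_F(q)\le\kappa$,*
$$(i_O)_*\langle q\otimes b\rangle=\langle q\otimes\beta\rangle\quad\text{in }KK(B_\eta,D\rtimes G).$$

*Proof.* Represent $\beta$ by a $G$-equivariant cycle on a module $\mathcal E'$. The ideals $\mathcal K(\mathcal E'D_O)$ have dense union in $\mathcal K(\mathcal E')$. So Lemma 4.1 applies with $I=D_O$ for large $O$. The resulting cycle restricts to a cycle $b$ on $\mathcal E=\mathcal E'D_O$. It is homotopic to $(i_O)_*b$ through the module $\{\zeta\in C([0,1],\mathcal E'):\zeta(0)\in\mathcal E\}$.

Along both homotopies, the action stays within $\kappa$ of an action of $G$. By Lemma 3.1, the homotopies are $5\kappa$-matricial after tensoring with $q$. ∎

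We need two more standard facts. First, every $G$-compact proper $G$-space maps equivariantly to some $P_d$, and any two such maps become equivariantly homotopic in a larger Rips complex.

Second, let $C$ be a $G$-$C_0(Y)$-algebra and $V$ a $G$-vector bundle on $Y$. The algebra $C$ acts by compact operators on $\Gamma_0(V)\otimes_{C_0(Y)}C$. With the zero operator, this module defines a class $m_V\in KK^G(C,C)$. The class depends only on the isomorphism class of $V$ and is additive in $V$.

### 4.2. Proof of (U)

Fix $c=(F,\varepsilon)$. Choose $\kappa>0$ with $\eta:=8\kappa<\varepsilon$. Take $\kappa'$ from Lemma 4.1 and put $\nu=\kappa'/8$. Take $O$ and $b=(\mathcal E,v,T)$ from Lemma 4.2, and fix an equivariant map $f:\overline O\to P_d$.

**Choice of the control.** The algebra $\mathcal K(\mathcal E)$ has an even, asymptotically $\Lambda$-invariant approximate unit [Ka, Lemma 1.4]. Replace $T$ by $(1-h)T(1-h)$, with $h$ far out in this approximate unit. This is a compact perturbation, so it changes no classes. Writing $Q=(1-T^2)^{1/2}\in\mathcal K(\mathcal E)$, we may thus assume that
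$$\|v_sTv_s^{-1}-T\|<\nu,\qquad\|v_sQv_s^{-1}-Q\|<\nu\qquad(s\in S).$$

Since $Q$ is compact, there is $\psi\in C_c(\overline O)$ with $0\le\psi\le1$ and
$$\|(1-s\psi)Q\|<\nu\qquad(s\in S),$$
where $(s\psi)(z)=\psi(zs)$. Choose a $d$-admissible $c'\succeq(F,\kappa)$ at which (T) holds for $S$, $\nu$ and $X=f\big(\bigcup_{s\in S}\operatorname{supp}(s\psi)\big)$.

**Cancellation.** Let $q$ be a quasi-representation at the control $c'$, and put $V=f^*V_q$. We compare $q\otimes b$ with the cycle
$$V\otimes b=\big(\Gamma_0(V)\otimes_{C_0(\overline O)}\mathcal E,\ \text{diagonal action},\ 1\otimes T\big).$$
The action of $V\otimes b$ is within $\kappa$ of an action of $G$. So both cycles are $5\kappa$-matricial. Also $\langle V\otimes b\rangle=\langle b\rangle\otimes j(m_V)$.

The section $\psi\cdot(w_q\circ f)$ defines an even contraction $W$ from the module of $q\otimes b$ to that of $V\otimes b$. It intertwines the two copies of $T$, and hence those of $Q$. On the direct sum of the two modules, with the second grading reversed, put
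$$T_t=\begin{pmatrix}T&tQW^*\\ tWQ&-T\end{pmatrix}\qquad(0\le t\le1).$$
These operators are compact perturbations of $T_0$. So each of them represents $\langle q\otimes b\rangle-\langle V\otimes b\rangle$.

We estimate the errors of $T_1$. The operator
$$1-T_1^2=(1-W^*W)Q^2\oplus(1-WW^*)Q^2$$
is positive, and by (T) its norm is at most $\|(1-\psi^2)Q^2\|+\nu\le3\nu$.

Conjugation by the action of $s$ moves the diagonal of $T_1$ by at most $\nu$. It turns $WQ$ into
$$(s\psi)\,w^s\,v_sQv_s^{-1},\qquad\text{where }w^s(z)=\lambda_sw_q(f(z)s)q(s)^*.$$
Replace in turn $v_sQv_s^{-1}$ by $Q$, then $w^s$ by $w_q\circ f$, then $s\psi$ by $\psi$. These steps cost at most $\nu$, $\nu$ and $2\nu$. So all errors of $T_1$ have norm at most $5\nu<\kappa'$.

Lemma 4.1 with $I=0$ now gives a path to a degenerate cycle. This path is $8\kappa$-matricial by Lemma 3.1(2). Therefore
$$\langle q\otimes b\rangle=\langle b\rangle\otimes j(m_V)\quad\text{in }KK(B_\eta,D_O\rtimes G).\tag{4.1}$$

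**Conclusion.** Define $\Delta_q:B_\eta\to M_n(C^*(G))$ by $x_s\mapsto q(s)\otimes u_s$. Then $\langle q\otimes\beta\rangle=[\Delta_q]\otimes j(\beta)$. Since $\beta\otimes\alpha=1$,
$$\langle q\otimes\beta\rangle\otimes j(\alpha)\otimes[\mathsf t]=[\Delta_q]\otimes[\mathsf t]=[q].$$
Combining this with Lemma 4.2 and (4.1) gives
$$[q]=\langle b\rangle\otimes j\big(m_{f^*V_q}\otimes[i_O]\otimes\alpha\big)\otimes[\mathsf t]\quad\text{in }KK(B_\eta,\mathbb C).$$
The right side depends only on $[V_q]=\chi_d(q)$. So if $\chi_d([q]-[q'])=0$, then $[q]=[q']$ in $KK(B_\eta,\mathbb C)$. By Lemma 3.2(1), $[q]=[q']$ in $\mathrm{QR}(c)$. This proves (U). ∎

### 4.3. Proof of (E)

Fix $d$, a $d$-admissible control $(F,\varepsilon)$, and $0<\eta<\varepsilon$. For separable $G$-algebras $D'$, put
$$\Phi(D')=K_0\big((C_0(P_d)\otimes D')\rtimes G\big),\qquad\Psi(D')=K_0\big(A_d\otimes(D'\rtimes G)\big).$$
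By descent, both are functors on $KK^G$.

The diagonal homomorphism $(a\otimes x)u_g\mapsto au_g\otimes xu_g$ induces a map $\Delta:\Phi\to\Psi$ that is natural for equivariant \*-homomorphisms. Every $KK^G$-class is a product of classes of such homomorphisms and inverses of such classes [Me]. So $\Delta$ is natural on $KK^G$. On $\Phi(\mathbb C)=K^0_G(P_d)$ we have $(\mathrm{id}\otimes\mathsf t)_*\circ\Delta=\mathrm{id}$.

A $G$-vector bundle $V$ on $P_d$ acts on $\Phi(D')$ through $m_V\otimes1_{D'}$. This action commutes with $KK^G$-morphisms in $D'$, and $[V]\cdot\mathbf 1=[V]$.

**Choice of the scale.** Apply Lemma 4.2 with $\kappa=\eta/5$ and $q$ trivial. It gives $O$ and a class $b_O\in KK(B_\eta,D_O\rtimes G)$ such that $(i_O)_*b_O$ is the pullback of $j(\beta)$.

The map $B_\eta\to C^*(G)$ sends $E$ to the projection with entries $(\theta(xh)\theta(xk))^{1/2}u_{h^{-1}k}$. This is the diagonal image of $p_\theta$. Hence
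$$(i_O)_*([E]\otimes b_O)=\beta_*\Delta(\mathbf 1)=\Delta(\beta_*\mathbf 1)\quad\text{in }\Psi(D).$$
By continuity of K-theory, $\Phi(D)=\varinjlim\Phi(D_O)$ and $\Psi(D)=\varinjlim\Psi(D_O)$. So after enlarging $O$ and pushing $b_O$ forward, there is $w\in\Phi(D_O)$ with
$$(i_O)_*w=\beta_*\mathbf 1,\qquad\Delta(w)=[E]\otimes b_O.\tag{4.2}$$

By continuity again, $w$ comes from $K_0(I\rtimes G)$ for an ideal
$$I=C_0(Y)\cdot(C_0(P_d)\otimes D_O),$$
where $Y\subset P_d\times\overline O$ is invariant and open with $G$-compact closure. Fix an equivariant map $f$ from $\overline O$ to a Rips complex. Choose $d'\ge d$ such that $f(\overline O)\subset P_{d'}$ and the two maps
$$\overline Y\to P_{d'},\qquad(x,z)\mapsto x,\qquad(x,z)\mapsto f(z),$$
are equivariantly homotopic.

**Realization.** Let $V$ be any $G$-vector bundle on $P_{d'}$. Its two pullbacks to $\overline Y$ are isomorphic, so they act in the same way on $K_0(I\rtimes G)$. Therefore
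$$(m_{f^*V})_*w=[V|_{P_d}]\cdot w.$$
Put
$$\zeta=m_{f^*V}\otimes[i_O]\otimes\alpha\in KK^G(D_O,\mathbb C),\qquad y=b_O\otimes j(\zeta)\otimes[\mathsf t]\in KK(B_\eta,\mathbb C).$$
By (4.2) and naturality of $\Delta$,
$$[E]\otimes y=(\mathrm{id}\otimes\mathsf t)_*\Delta(\zeta_*w)=\zeta_*w=[V|_{P_d}]\cdot\alpha_*\beta_*\mathbf 1=[V|_{P_d}].$$
By Lemma 3.2(2), $[V|_{P_d}]\in\chi_d(\mathrm{QR}(F,\varepsilon))$. Classes of bundles generate $K_G^0(P_{d'})$, so (E) follows. ∎

This proves Theorem C. Theorem A follows from Theorems B and C and the Higson–Kasparov theorem.

## 5. Proof of Theorem D

Let $\Gamma=\mathbb Z/2\wr G$. Its elements are pairs $(A,g)$ with $A\subset G$ finite and $g\in G$.

Suppose that $G$ is MF. Lemma 2.1 gives a homomorphism $\sigma:G\to U(\mathcal Q)$. Let $p\in\mathcal Q$ be the class of the rank-one projections onto the vectors $v_m$. The projections $p_g=\sigma(g)p\sigma(g)^*$ are nonzero and mutually orthogonal. So
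$$(A,g)\longmapsto\Big(1-2\sum_{h\in A}p_h\Big)\sigma(g)$$
is a homomorphism $\Gamma\to U(\mathcal Q)$. The image of $(A,g)$ conjugates $p_e$ to $p_g$. Hence an element of the kernel has $g=e$, and then $A=\emptyset$. Thus $\Gamma$ is MF, and Theorem A applies to it.

Conversely, suppose that (E) holds for $\Gamma$. Let $a=(\{e\},e)$ and fix $g\in G\setminus\{e\}$. The element $t=agag^{-1}$ has order two. For large $d$, it fixes the midpoint $x$ of the edge $\{e,t\}$ in the Rips complex $P_d$ of $\Gamma$.

By [LO, Corollary 2.7], every $P_{d'}$ carries a $\Gamma$-vector bundle whose fibres are nonzero multiples of the regular representations of the stabilizers. So (E) gives, at arbitrarily strong controls, quasi-representations $q$ of $\Gamma$ such that $t$ has the eigenvalue $-1$ on $V_q(x)$.

By (T), $\|q(t)-1\|\to2$ as the control strengthens. Since $a^2=e$, we also have $\|q(t)-1\|\le2\|q(g)-1\|+o(1)$. Thus $G$ has arbitrarily accurate quasi-representations with $\|q(g)-1\|\ge1/2$. Taking direct sums over increasing finite sets of elements $g$ embeds $G$ in some $U(\mathcal Q)$. ∎
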